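\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{\bf Modularity of Open Gromov-Witten Potentials of Symplectic Tori}
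\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the generating series of holomorphic polygons bounded by transverse affine Lagrangians in a symplectic torus have canonical modular completions, in every dimension and for any number of sides. Depending on the K\"ahler parameters, the completions transform as elliptic, Hilbert or Siegel modular forms. They satisfy a holomorphic anomaly equation and define an $A_\infty$ structure isomorphic to the Fukaya structure. For torsion branes, it follows that the Fukaya products become weakly holomorphic modular forms after a change of coordinates.
\end{abstract}

\section{Introduction}

Let $X=V/\Lambda$ be a torus of dimension $2n$ with a constant rational symplectic form $\omega$. For affine Lagrangian branes $\bL_0,\dots,\bL_k$ in $X$, the structure constants of the Fukaya product $m_k$ are series
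\begin{equation}\label{eq:F}
F(T;\alpha,\beta)=\sum_{v\in\alpha+M}N(v)\,e\big(\tfrac12(Tv,v)+(\beta,v)\big),\qquad e(x)=e^{2\pi ix}.
\end{equation}
Here $T$ is the complexified K\"ahler parameter and $M$ is a quadratic lattice of rank $n(k-1)$. The vectors $\alpha$ and $\beta$ record the positions and holonomies of the branes, and $N(v)$ is the signed number of holomorphic polygons in the homotopy class $v$. We call $F$ an open Gromov-Witten potential. It is an expansion at the large volume limit. Mirror symmetry predicts that it comes from an object over the global K\"ahler moduli space, which is an arithmetic quotient.

Lau and Zhou \cite{LZ} confirmed this for the potentials \cite{CHL} of the elliptic orbifolds $\mathbb P^1_{3,3,3}$, $\mathbb P^1_{2,4,4}$ and $\mathbb P^1_{2,2,2,2}$. For $\mathbb P^1_{2,3,6}$ the coefficients turned out to be only mock modular \cite{BRZ,BKR}. Bringmann, Kaszian and Zhou \cite{BKZ1,BKZ2} then proved mock modularity for counts of convex planar polygons under rationality conditions. These results concern $n=1$, where $N(v)$ is supported on explicit polyhedral cones. In higher dimensions the series \eqref{eq:F} are Fukaya's multi-theta functions \cite{Fuk02}. The walls across which $N(v)$ jumps are then determined by a Riemann-Hilbert problem, and no such explicit description is available in general. In this paper we treat all $n$ and $k$.

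We fix a finite collection of affine Lagrangian branes that are \emph{pairwise transverse}: any two either meet transversely or are disjoint. Products are taken over sequences of distinct branes, as in the transversal pre-categories of \cite{KS}. The parameter $T$ ranges over a tube domain $\cH$ acted on by a group $G$, see Section \ref{sec:groups}. One may always take the upper half plane and $\mathrm{SL}_2$, with $T=\tau$. For suitable branes in a power of an elliptic curve one may take the Siegel upper half space and $\mathrm{Sp}_{2n}$. We write $L_i\subset V$ for the direction of $\bL_i$.

\begin{thm}\label{thm:mod}
Every potential \eqref{eq:F} has a canonical completion $\widehat F(T;\alpha,\beta)$, smooth in $T$, with the following properties.
\begin{enumerate}
\item There is a congruence subgroup $\Gamma\subset G$ such that, for $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ and $(\alpha',\beta')=(d\alpha-c\beta,\,a\beta-b\alpha)$,
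\begin{equation}\label{eq:law}
e\big(-\tfrac12(\alpha',\beta')\big)\,\widehat F(\gamma T;\alpha',\beta')=\rho(\gamma,T)\,e\big(-\tfrac12(\alpha,\beta)\big)\,\widehat F(T;\alpha,\beta).
\end{equation}
Here $\rho$ is a holomorphic automorphy factor with $\rho^2=\det(cT+d\,|\,L_0)^{k-1}$. For $\mathrm{SL}_2$ the weight is $n(k-1)/2$.
\item For almost all positions of the branes, $F$ is the limit of $\widehat F$ as $\overline T\to-i\infty$ with $T$ fixed, in the sense of \eqref{eq:limit}.
\end{enumerate}
\end{thm}

The completions are compatible with the categorical structure, and this compatibility determines their failure to be holomorphic.

\begin{thm}\label{thm:cat}
The functions $\widehat F$ are the degree zero components of a family $\widehat\fm=(\widehat\fm_k)_{k\ge2}$ of multilinear operations on the Floer complexes, with coefficients in the $(0,*)$-forms on $\cH$. All components obey the law \eqref{eq:law}, and
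\begin{equation}\label{eq:anomaly}
\dbar\,\widehat\fm+\widehat\fm\circ\widehat\fm=0 .
\end{equation}
In particular, for each $T$ the functions $\widehat F$ define an $A_\infty$ structure. It is isomorphic to the Fukaya $A_\infty$ structure at $T$, by an isomorphism with linear term the identity whose higher terms are finite sums of iterated integrals.
\end{thm}

A solution of \eqref{eq:anomaly} is the Dolbeault description of a holomorphic family of $A_\infty$ structures. Suppose that the branes are \emph{torsion}, meaning that their positions and holonomies are rational. After shrinking $\Gamma$, the family then descends to $\Gamma\backslash\cH$. Over a modular curve we can remove the anomaly altogether.

\begin{thm}\label{thm:hol}
Suppose that the branes are torsion and $T=\tau$. There is an $A_\infty$ structure $m'(\tau)$ on the Floer complexes such that the structure constants of $m'_k$ are weakly holomorphic modular forms of weight $n(k-1)/2$ for a congruence subgroup, and $m'(\tau)$ is isomorphic to the Fukaya structure at every $\tau$.
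\end{thm}

The reason for modularity is the following. Each conformal disc $z$ assigns to a homotopy class $v$ its least Dirichlet energy. This energy is a Siegel majorant of the area form, and $v$ contains a holomorphic map exactly when its negative component vanishes. So the moduli space of discs maps to the symmetric space of $M\otimes\R$, and $N(v)$ is an intersection number with a special cycle. We define $\widehat F$ by integrating a Kudla-Millson theta form over the moduli space of discs. The boundary of that space produces \eqref{eq:anomaly}.

\begin{remark}
The quadratic space of a sequence of Lagrangian subspaces and its splitting along diagonals are due to Thomas \cite{Tho}; the area form also plays a central role in \cite{Fuk02}. The theta forms originate in \cite{KM}, and their description by Mathai-Quillen forms is due to Garcia \cite{Gar} and Branchereau \cite{Bra}. Kudla and Funke \cite{Kud,FK} obtained the completions of Zwegers \cite{Zwe} and of \cite{ABMP} by integrating these forms over cubes and simplices; see also \cite{Liv}. Polishchuk \cite{Pol} used $A_\infty$ identities to prove modularity of certain triple products for $n=1$. Equation \eqref{eq:anomaly} is an open string analogue of the anomaly equation of \cite{BCOV}. Theorem \ref{thm:hol} is what homological mirror symmetry for tori \cite{Fuk02,KS,AS} leads one to expect; our proof does not use a mirror. For closed Gromov-Witten theory of abelian varieties and modular forms, see \cite{Obe}.
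\end{remark}

\begin{remark}
We do not treat non-transversal products, such as those with a repeated brane. For $n=1$ they are constructed in \cite{Kaj}.
\end{remark}

\subsection*{Structure of the paper}
Section \ref{sec:prelim} constructs the theta forms and proves their transformation law. Section \ref{sec:GW} studies the period map of the moduli space of discs and defines the completions. Section \ref{sec:cat} proves the anomaly equation and the comparison with polygon counts. Section \ref{sec:global} proves Theorem \ref{thm:hol} and gives examples.

\section{Preliminaries on modular forms}\label{sec:prelim}

\subsection{Modular groups and K\"ahler moduli}\label{sec:groups}

Fix a constant complex structure $J$ compatible with $\omega$. Let $A\subset\operatorname{End}(\Lambda\otimes\Q)$ be a unital $\Q$-subalgebra that commutes with $J$, is closed under the adjoint $*$ of $\omega$, and preserves the direction of each brane. Then $*$ is also the adjoint for the metric $\omega(\cdot,J\cdot)$, so $A_\R$ is semisimple. Put
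\[
\cH=\{T=B+iY:\ B,Y\in A_\R\text{ self-adjoint},\ Y>0\}.
\]
For $T\in\cH$, the form $\omega_T=\omega(T\cdot,\cdot)$ is a complexified K\"ahler form that vanishes on the branes. If $J$ is rational and $A$ is maximal, every constant complexified K\"ahler form vanishing on the branes arises in this way. The group
\[
G=\Big\{\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in \mathrm{GL}_2(A):\ \gamma^*\begin{pmatrix}0&1\\-1&0\end{pmatrix}\gamma=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\Big\}
\]
acts on $\cH$ by $\gamma T=(aT+b)(cT+d)^{-1}$. Congruence subgroups are defined using the lattice $\Lambda\oplus\Lambda$. Write $\sj=cT+d$ and $\bar\sj=c\overline T+d$, and extend $*$ complex linearly. As for the Siegel upper half space,
\begin{equation}\label{eq:Im}
\operatorname{Im}\gamma T=(\bar\sj^*)^{-1}\,Y\,\sj^{-1},\qquad \dd\overline{\gamma T}=(\bar\sj^*)^{-1}\,\dd\overline T\;\bar\sj^{-1}.
\end{equation}

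\begin{example}
The algebra $A=\Q$ is always allowed and gives $\mathrm{SL}_2(\Q)$. A totally real field gives a Hilbert modular group. If $V=\R^2\otimes\R^n$ and all directions have the form $l\otimes\R^n$, then $A=M_n(\Q)$ gives $\mathrm{Sp}_{2n}(\Q)$.
\end{example}

\subsection{Theta forms}

Let $E$ be an oriented Euclidean vector bundle of rank $\nu$, with metric connection $\nabla$ and curvature $R$. The Mathai-Quillen form \cite{MQ} of a section $f$ is the Berezin integral
\begin{equation}\label{eq:MQ}
\Th(f)=\pm(2\pi)^{-\nu/2}\int \dd\chi\ \exp\big(-\tfrac12|f|^2+\chi\cdot\nabla f-\tfrac12\chi\cdot R\chi\big).
\end{equation}
Here $\chi$ is an odd variable in $E$ that anticommutes with $1$-forms. The sign is chosen so that the term without curvature is $(2\pi)^{-\nu/2}e^{-|f|^2/2}\,\nabla f_1\wedge\dots\wedge\nabla f_\nu$ in an oriented orthonormal frame. The form $\Th(f)$ is closed, and it is multiplicative under direct sums.

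Let $M$ be a lattice in a real vector space $U$, with a nondegenerate rational symmetric form $(\cdot,\cdot)$. Suppose that $A$ acts on $M\otimes\Q$, with $(av,w)=(v,a^*w)$. Let $D$ be the space of orthogonal decompositions $U=U_z^+\oplus U_z^-$ into $A_\R$-stable positive and negative definite subspaces. We assume that $D$ is nonempty. It is then a contractible symmetric space. Each $z\in D$ has a positive definite majorant
\[
\ip{v,w}_z=(v^+,w^+)-(v^-,w^-),\qquad \|v\|_z^2=\ip{v,v}_z .
\]
Let $\Pi$ be the projection onto $U^-$. Put $\nu=\dim U^-$, and orient the bundle $U^-$ over $D$.

Let $Y$ vary as well. Give $U^-$ the metric $4\pi\ip{Y\cdot,\cdot}$ and the metric connection $\Pi\,\dd+\frac12Y^{-1}\dd Y$, and set $\Phi_v=\Th(v^-)$. We regard $\Phi_v$ as a form on $\cH\times D$ by substituting $\dd Y=\frac i2\dd\overline T$. This amounts to working modulo the differential ideal generated by $\dd T$, so $(\dbar+\dd_D)\Phi_v=0$. For $\alpha,\beta\in U$ define
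\begin{equation}\label{eq:Theta}
\Theta(T;\alpha,\beta)=\sum_{v\in\alpha+M}e\big(\tfrac12(Tv,v)+(\beta,v)\big)\,\Phi_v .
\end{equation}
Then $(\dbar+\dd_D)\Theta=0$.

\subsection{The transformation law}

\begin{prop}\label{prop:theta}
For $\gamma$ in a congruence subgroup, the form $\Theta$ satisfies \eqref{eq:law}, where the left side is pulled back by $\gamma$. The automorphy factor $\rho=\rho_U$ is independent of $z,\alpha,\beta$ and satisfies $\rho_U^2=\det(\sj\,|\,U)$. After shrinking the subgroup, the following also hold.
\begin{enumerate}
\item For given $\alpha,\beta\in M\otimes\Q$, we have $\gamma^*\Theta(\cdot\,;\alpha,\beta)=\rho_U\,\Theta(\cdot\,;\alpha,\beta)$.
\item For a given rational orthogonal splitting $U=U'\oplus U''$ of $A$-modules, $\rho_U=\rho_{U'}\rho_{U''}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\Xi=\Pi\,\dd\Pi$, a $1$-form with values in $\operatorname{Hom}(U^+,U^-)$ that commutes with $A$. The covariant derivative of $v^-$ and the curvature are
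\[
\Xi v^++\tfrac12Y^{-1}\dd Y\,v^-,\qquad -\Xi\wedge\Xi^t-\tfrac14(Y^{-1}\dd Y)^2,
\]
where the transpose refers to $\ip{\cdot,\cdot}$. Define an even nilpotent vector $\zeta$ in $U$ by
\[
\ip{\zeta,v}=\ip{\chi,\ Y\Xi v^++\tfrac i4\,\dd\overline T\,v^-}\qquad(v\in U).
\]
The last two terms in the exponent of \eqref{eq:MQ} become $4\pi\ip{\zeta,v}-2\pi\ip{Y^{-1}\zeta,\zeta}$. Let $\Omega$ act as $T$ on $U^+$ and as $-\overline T$ on $U^-$, so that $\operatorname{Im}\Omega=Y$. Taking the Berezin integral in a frame orthonormal for $\ip{\cdot,\cdot}$, we obtain
\begin{equation}\label{eq:explicit}
e\big(-\tfrac12(\alpha,\beta)\big)\,\Theta=\text{const}\cdot\det(Y|U^-)^{-1/2}\int\dd\chi\ \vartheta[\alpha,\beta](\Omega,-2i\zeta),
\end{equation}
where
\[
\vartheta[\alpha,\beta](\Omega,w)=e\big(-\tfrac12(\alpha,\beta)\big)\sum_{v\in\alpha+M}e\big((\beta,v)\big)\exp\Big(\pi i\ip{\Omega v,v}+2\pi i\ip{w,v}+\tfrac\pi2\ip{Y^{-1}w,w}\Big).
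\]
This is a normalized Riemann theta function with characteristics.

The map $(\alpha,\beta)\mapsto(\alpha',\beta')$ is a rational symplectic representation of $G$ on $U\oplus U$. Some congruence subgroup therefore maps into the principal subgroup of level four of $\mathrm{Sp}(M\oplus M^\vee)$. The induced action on period matrices sends the matrix $\Omega$ of $T$ to the matrix $\Omega'$ of $\gamma T$. Its automorphy matrix $\sk$ equals $\sj$ on $U^+$ and $\bar\sj$ on $U^-$. In level four, the classical transformation law \cite[Chapters II and V]{Igu} reads
\begin{equation}\label{eq:classical}
\vartheta[\alpha',\beta']\big(\Omega',(\sk^t)^{-1}w\big)=(\det\sk)^{1/2}\,\vartheta[\alpha,\beta](\Omega,w).
\end{equation}
The square root is continuous in $\Omega$ and independent of $\alpha,\beta,w$. The identity is one of power series in $w$, so it holds for nilpotent $w$.

In \eqref{eq:explicit} at $\gamma T$, replace $\chi$ by $\bar\sj\chi$. By \eqref{eq:Im}, the resulting vector $\zeta'$ satisfies
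\[
\ip{\zeta',v}=\ip{\chi,\ Y\Xi\,\sj^{-1}v^++\tfrac i4\,\dd\overline T\;\bar\sj^{-1}v^-}=\ip{\zeta,\sk^{-1}v}.
\]
So \eqref{eq:classical} applies. The substitution contributes $\det(\bar\sj|U^-)^{-1}$, and the factor $\det(Y|U^-)^{-1/2}$ contributes $|\det(\sj|U^-)|$. Thus the law holds with
\[
\rho_U=(\det\sk)^{1/2}\,\frac{|\det(\sj|U^-)|}{\det(\bar\sj|U^-)},\qquad \rho_U^2=\det(\sj|U^+)\det(\sj|U^-)=\det(\sj|U).
\]
Since $\rho_U$ is continuous and $D$ is connected, $\rho_U$ is holomorphic in $T$ and independent of $z$.

For rational $\alpha,\beta$, the function $\vartheta[\alpha,\beta]$ is unchanged when we add sufficiently divisible lattice vectors to $\alpha$ and $\beta$. This gives (1). For (2), choose lattices with $M'\oplus M''\subset M$. At a split point $z$, the function $\vartheta[0,0]$ of $M$ is a finite sum of products of theta functions of $M'$ and $M''$ with rational characteristics, and it is not identically zero. Applying \eqref{eq:classical} to each term shows that $(\det\sk)^{1/2}$ is multiplicative on a small enough congruence subgroup. The other factors of $\rho_U$ are clearly multiplicative.
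\end{proof}

\section{Open Gromov-Witten potentials of symplectic tori}\label{sec:GW}

A brane is an affine Lagrangian subtorus with a grading, the translation-invariant spin structure, and a constant unitary connection on the trivial line bundle. Fix distinct branes $\bL_0,\dots,\bL_k$ from our collection, with $k\ge2$ and indices taken modulo $k+1$. We assume $L_{i-1}\cap L_i=0$ for all $i$, since otherwise one of the Floer complexes vanishes.

\subsection{Polygons and the period map}

Let $U=(\bigoplus_iV/L_i)/V$ be the space of configurations of affine planes $x_i+L_i$, up to a common translation. A configuration has vertices $p_i\in(x_{i-1}+L_{i-1})\cap(x_i+L_i)$ and edges $e_i=p_{i+1}-p_i\in L_i$. The edges identify $U$ with the kernel of the sum map $\bigoplus_iL_i\to V$. Put
\[
(v,v)=\sum_i\omega(p_i,p_{i+1}),\qquad M=\{v\in U:\ e_i\in\Lambda\text{ for all }i\}.
\]
Thus $\frac12(v,v)$ is the symplectic area of the polygon. As $A_\R$-modules, $V=L_i\oplus JL_i\cong L_i^2$. Hence all the $L_i$ are isomorphic, and
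\begin{equation}\label{eq:module}
U\cong L_0^{\,k-1}.
\end{equation}

Let $K$ be the moduli space of discs with $k+1$ cyclically ordered boundary points. It has dimension $k-2$. For $z\in K$, let $W(x)$ be the space of $H^1$ maps from the disc to $V$ whose trace on the $i$-th arc lies in $x_i+L_i$. If $x$ represents $v\in U$, set
\[
\|v\|_z^2=\min_{u\in W(x)}\int|\dd u|^2 .
\]

\begin{lem}\label{lem:hodge}
The form $(\cdot,\cdot)$ is nondegenerate, and $\|\cdot\|_z$ is the majorant of a point of $D$, which we also call $z$. The space $W(x)$ contains a holomorphic map if and only if $v^-=0$, and that map is then unique. The Cauchy-Riemann operator on $W(0)$ is injective with cokernel $U_z^-$. A holomorphic polygon is regular if and only if the section $v^-$ over $K$ vanishes transversely there.
\end{lem}

\begin{proof}
On $V$-valued $L^2$ one-forms, consider the orthogonal involution $\sigma\xi=-J\circ\xi\circ j$, where $j$ is the complex structure of the disc. It is $+1$ on complex linear forms and $-1$ on antilinear forms. It satisfies $\ip{\sigma\xi,\xi'}_{L^2}=\int\omega(\xi\wedge\xi')$. Let $\cK$ be the space of all $\dd u$ with $u\in W(x)$ for some $x$, and let $\cK_0=\dd W(0)$. The only constant in $W(0)$ is zero, so $\cK_0$ is closed. Also $\cK/\cK_0=U$. We claim that
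\begin{equation}\label{eq:perp}
\cK=(\sigma\cK_0)^\perp .
\end{equation}

Maps that vanish near the marked points are dense in $W(0)$: first truncate radially in $V$, then multiply by logarithmic cutoff functions. For such a map $w$ and for $u\in W(x)$, we have $\int\omega(\dd u\wedge\dd w)=0$. This follows from a partition of unity and Stokes' theorem, because each $L_i$ is isotropic. Conversely, let $\xi$ be orthogonal to $\sigma\cK_0$. Testing with compactly supported $w$ gives $\xi=\dd u$ with $u\in H^1$. Testing with $w$ supported near the $i$-th arc shows that $\omega(u,l)$ is constant on that arc for every $l\in L_i$. So $u$ is constant modulo $L_i$ there. This proves \eqref{eq:perp}.

The differentials of energy minimizers thus form the space $(\cK_0\oplus\sigma\cK_0)^\perp\cong U$, which is $\sigma$-invariant. By \eqref{eq:perp}, the integral $\int\omega(\dd u\wedge\dd u)$ depends only on $v$. A piecewise smooth representative shows that it equals $(v,v)$. So the eigenspaces of $\sigma$ give the required decomposition. They are $A_\R$-stable because $A$ commutes with $\sigma$, preserves $\cK_0$ and is closed under adjoints.

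Finally, write $u=u_{\min}+w$ with $w\in W(0)$. Then $\dbar u=v^-+\dbar w$ is an orthogonal decomposition, and $\|\dbar w\|^2=\frac12\|\dd w\|^2$. The antilinear forms orthogonal to all $\dbar w$ are exactly $U_z^-$. The remaining assertions follow.
\end{proof}

We call the resulting map $K\to D$ the period map.

\subsection{Degenerating discs}

The compactification $\overline K$ is the associahedron. We cover it by finitely many plumbing charts, obtained as follows. From a stable disc, remove strip-like neighbourhoods of the nodes, leaving compact \emph{cores}. Vary their complex structure by a Beltrami coefficient that is supported in the interior and depends linearly on a parameter $p$ in a small closed cube. Then join the cores by \emph{necks} $[0,\ell_e]\times[0,1]$ with $\ell_e\ge\ell_0$. The functions $p$ and $e^{-\pi\ell_e}$ are smooth coordinates on $\overline K$.

The two sides of a neck $e$ lie on two arcs $i,j$. We call the neck, and the corresponding face of $\overline K$, \emph{transverse} if $L_i\cap L_j=0$. Let $\sn_e(v)$ be the component of $x_j-x_i$ orthogonal to $L_i+L_j$. It vanishes for transverse necks. In the transverse case, cutting a polygon at the intersection of the planes $i$ and $j$ gives an orthogonal splitting $U=U'\oplus U''$ into the spaces of the two smaller polygons.

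Let $K^+$ be $\overline K$ with its non-transverse faces removed. Choose $\epsilon\in(0,\pi]$ small in terms of the $L_i$, as specified below, and choose $\ell_0\ge1$ with $e^{-\epsilon\ell_0}\le\frac12$. On each chart of $K^+$ we use the coordinates
\begin{equation}\label{eq:coords}
p,\qquad r_e=e^{-\epsilon\ell_e}\ \ (e\text{ transverse}),\qquad\log\ell_e\ \ (e\text{ non-transverse}).
\end{equation}
Smooth functions on $\overline K$ are Lipschitz in these coordinates. Write $\ell$ for the total length of the non-transverse necks, and $|\cdot|$ for a fixed norm on $U$. Below, $C$ denotes a positive constant that may change from line to line.

\begin{prop}\label{prop:degen}
The period map extends continuously to $K^+$. In each chart it has the following properties.
\begin{enumerate}
\item The function $\log\|v\|_z$ is Lipschitz in the coordinates \eqref{eq:coords}, uniformly in $v\ne0$. In particular, the operator norm of $\dd\Pi$ with respect to $\|\cdot\|_z$ is bounded.
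\item On a transverse face, it is the direct sum of the period maps of $U'$ and $U''$.
\item The function $\|v\|_z^2$ is analytic on each stratum, and it is definable in the structure $\R_{\mathrm{an},\exp}$.
\item We have $C^{-1}(1+\ell)^{-C}|v|^2\le\|v\|_z^2\le C(1+\ell)|v|^2$ and $\|v\|_z^2\ge\sum_e\ell_e|\sn_e(v)|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
We first minimize the energy over each neck. Let $t\in[0,1]$ be the coordinate across the neck. On the neck and on collars in the adjacent cores, write $u=u_0+t\,\sn_e+w$. Here $u_0$ is a constant depending linearly on $x$, and $w$ has the linear boundary conditions $L_i,L_j$. The energy of $u$ on the neck is $\ell_e|\sn_e|^2+\int|\dd w|^2$.

In suitable unitary coordinates, $L_i=\R^n$ and $L_j=\bigoplus_me^{i\theta_m}\R$ with $0\le\theta_m<\pi$. The functions $e^{i\mu t}$ in the $m$-th coordinate, with $\mu\in\theta_m+\pi\Z$, form an orthonormal basis adapted to these boundary conditions. Let $\varphi$ and $\psi$ be the coefficients of one such mode of $w$ at the two ends of the neck. Put $\lambda=|\mu|$ and $q=e^{-\lambda\ell_e}$. The least energy of this mode on the neck is
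\begin{equation}\label{eq:mode}
\lambda\,\frac{(1+q^2)(\varphi^2+\psi^2)-4q\varphi\psi}{1-q^2}\quad(\lambda>0),\qquad\qquad\frac{(\varphi-\psi)^2}{\ell_e}\quad(\lambda=0).
\end{equation}
Zero modes occur only on non-transverse necks. We require $\epsilon$ to be at most every positive $\lambda$, so that $q\le\frac12$.

For $|q|\le\frac12$, the first expression in \eqref{eq:mode} lies between $\frac13$ and $3$ times $\lambda(\varphi^2+\psi^2)$. The sum of the latter quantities over all modes is bounded by a constant times the energy of $w$ on the collars. Hence $\|v\|_z^2$ is the minimum, over $H^1$ maps on the cores, of a bounded quadratic form $\cE_z$. This form is the sum of the energies of the cores, the terms \eqref{eq:mode}, and the terms $\ell_e|\sn_e|^2$.

The derivative of each summand of $\cE_z$ in any of the coordinates \eqref{eq:coords} is bounded by a uniform constant times that summand. For $p$ this is clear. For $r_e$ it holds because $q=r_e^{\lambda/\epsilon}$ has derivative bounded uniformly in $\lambda$. For $\log\ell_e$ it holds because $\lambda\ell_eq$ is bounded. Thus $\cE_z\le e^{C|z-z'|}\cE_{z'}$, and taking minima gives (1) and the continuous extension. The bound on $\dd\Pi$ follows from $\ip{v,w}_z=((1-2\Pi)v,w)$.

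At $r_e=0$, the expression \eqref{eq:mode} becomes $\lambda\varphi^2+\lambda\psi^2$. This is the least energy on two half-infinite strips, which gives (2). In (4), the first inequality follows from (1). The second follows by evaluating $\cE_z$ on test maps depending linearly on $x$. The third is immediate from the formula for $\cE_z$.

It remains to prove (3). Every $q$ is a monomial in finitely many variables $e^{-\lambda\ell_e}$ with $\epsilon\le\lambda\le\pi$. Let $\cE^1$ be obtained from $\cE_z$ by omitting the terms $\ell_e|\sn_e|^2$ and replacing $\ell_e$ by $1$ in the zero modes. By \eqref{eq:mode}, $\cE^1$ is an analytic family of bounded forms in $p$ and in these variables, on a neighbourhood of the compact set where they have absolute value at most $\frac12$.

The form $\cE^1$ is coercive on maps with $x=0$. Indeed, a null vector is constant on each core and has the same value across each neck, so it lies in $L_0\cap L_1=0$. Coercivity then follows from Rellich's lemma. Now minimize $\cE_z$ in two steps. First minimize along the closed subspace of finite codimension where $x=0$ and $\varphi=\psi$ for every zero mode. This step involves only $\cE^1$, and its result is analytic by the Lax-Milgram theorem. The remaining minimization is finite dimensional, with coefficients rational in the $\ell_e$. So $\|v\|_z^2$ is a rational expression in the $\ell_e$ and in restricted analytic functions of $p$ and the $e^{-\lambda\ell_e}$.
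\end{proof}

\subsection{Modular completions}\label{sec:completion}

Fix corners $y_i\in\bL_{i-1}\cap\bL_i$, where $y_0$ is the output. Homotopy classes of polygons in $X$ with these corners correspond to the $v\in U$ with $y_i+e_i=y_{i+1}$ in $X$ for all $i$. If there are none, all the series below are zero. Otherwise they form a coset $\alpha+M$. The holonomy around the class $v$ is $e((\beta,v))$, where $(\beta,v)$ is the sum of the connection forms evaluated on the edges. Its $\omega_T$-area is $\frac12(Tv,v)$.

By Lemma \ref{lem:hodge}, the polygons are rigid when $\nu=k-2$. In that case $N(v)$ is the signed number of zeros of $v^-$ on $K$, provided that the branes are in generic position. This gives the series \eqref{eq:F}. Genericity is discussed in Section \ref{sec:limit}.

For any $\nu$, we pull back \eqref{eq:Theta} by the period map and define
\begin{equation}\label{eq:Fhat}
\widehat F(T;\alpha,\beta)=\int_K\Theta(T;\alpha,\beta).
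\end{equation}
This is a $(0,\nu-k+2)$-form on $\cH$. It is a function in the rigid case, and it is zero if $\nu<k-2$.

\begin{lem}\label{lem:conv}
For $v\in\alpha+M$ we have $\|v\|_z^2\ge\ell/C$. For all $\eta>0$,
\begin{equation}\label{eq:sum}
\sum_{v\in\alpha+M}e^{-\eta\|v\|_z^2}\le C(1+\eta^{-1})^C(1+\ell)^C\,e^{-\eta\ell/C}.
\end{equation}
Consequently \eqref{eq:Fhat} converges absolutely, together with all its derivatives in $T$, locally uniformly on $\cH$. If $T=\tau$ and $y=\operatorname{Im}\tau$, then $|\widehat F|\le C(y+y^{-1})^C$.
\end{lem}

\begin{proof}
For a non-transverse neck, the branes $\bL_i$ and $\bL_j$ are disjoint. So $\sn_e(v)\ne0$ for all $v\in\alpha+M$. These vectors lie in a translate of a lattice, so they are bounded away from zero. The first claim now follows from Proposition \ref{prop:degen}(4).

For \eqref{eq:sum}, use this bound on one half of the exponent, and the bound $\|v\|_z^2\ge C^{-1}(1+\ell)^{-C}|v|^2$ on the other half.

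By \eqref{eq:explicit} and Proposition \ref{prop:degen}(1), the coefficients of the $v$-th term of $\Theta$ in the coordinates \eqref{eq:coords} are bounded by
\[
C\big(\|Y\|+\|Y^{-1}\|\big)^C(1+\|v\|_z)^C\,e^{-\pi\ip{Yv,v}_z}.
\]
The same holds for their derivatives in $T$. The remaining claims follow from \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mod}(1)]
Integrate the identity of Proposition \ref{prop:theta} over $K$, and use \eqref{eq:module}. Since that identity holds pointwise on $K$, the integral at $(\gamma T;\alpha',\beta')$ also converges absolutely. The argument applies for every $\nu$.
\end{proof}

\section{Modularity of Fukaya categories}\label{sec:cat}

\subsection{The holomorphic anomaly equation}

The Floer complex $CF(\bL,\bL')$ has a summand for each intersection point $y$. It is the complexified orientation line $o_y$, placed in degree $\deg y$. We use the following standard facts \cite[Sections 11 and 12]{Sei}. The Cauchy-Riemann operator of a polygon has index $\deg y_0-\sum_{i\ge1}\deg y_i$. An orientation of its determinant line gives an isomorphism $o_{y_k}\otimes\dots\otimes o_{y_1}\cong o_{y_0}$. These isomorphisms are compatible with linear gluing, under the Koszul sign rule.

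By Lemma \ref{lem:hodge}, the determinant line is $\det(U^-)^\vee$. So $\Theta$ is naturally a $\nu$-form with values in multilinear maps of degree $-\nu$. Summing over the corners gives a form $\Theta_k$ on $\cH\times K^+$, of total degree zero, with values in
\[
\operatorname{Hom}\big(CF(\bL_{k-1},\bL_k)\otimes\dots\otimes CF(\bL_0,\bL_1),\ CF(\bL_0,\bL_k)\big).
\]
We put $\widehat\fm_k=\int_K\Theta_k$. Its matrix entries are the forms \eqref{eq:Fhat}.

We orient the associahedra so that their cellular chains form the $A_\infty$ operad \cite{MSS}. Then the Gerstenhaber product $\circ$ carries the usual signs. We also view families of operations as coderivations of the bar coalgebra on sequences of distinct branes. This coalgebra is finite dimensional.

\begin{prop}\label{prop:anomaly}
We have $\dbar\,\widehat\fm+\widehat\fm\circ\widehat\fm=0$.
\end{prop}

\begin{proof}
Consider a transverse face $K'^+\times K''^+$, separating the arcs $i$ and $j$. We claim that on this face $\Theta_k$ is the composition of the forms of the two smaller polygons.

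In a class $v\in\alpha+M$, the planes $i$ and $j$ meet in a lift of some point $y\in\bL_i\cap\bL_j$. Cutting there identifies $\alpha+M$ with the disjoint union over $y$ of the products $(\alpha'_y+M')\times(\alpha''_y+M'')$. Area and holonomy are additive under this cutting. By Proposition \ref{prop:degen}(2) and the multiplicativity of \eqref{eq:MQ}, we have $\Phi_v=\Phi_{v'}\wedge\Phi_{v''}$ for the direct sum orientation of $U^-$.

This orientation agrees with the one given by linear gluing. To see this, take $v\in U'^-\oplus U''^-$ and preglue the two minimizers along a long neck. By Proposition \ref{prop:degen}(2), the energy of the preglued map exceeds the minimum in its class by $o(1)$. Its differential is therefore $L^2$-close to that of the minimizer. So the linear gluing map on cokernels is close to the projection $U'^-\oplus U''^-\to U_z^-$. This proves the claim.

Now apply Stokes' theorem in each chart, using a smooth partition of unity on $\overline K$ and cutoffs in the variables $\log\ell_e$. The theorem applies because $\Theta$ is the pullback of a smooth form on $\cH\times D$ by a locally Lipschitz map \cite[4.1.14]{Fed}. By \eqref{eq:sum}, the errors from the cutoffs tend to zero. Since $(\dbar+\dd_K)\Theta_k=0$, the form $\dbar\,\widehat\fm_k$ is given by the integrals over the transverse faces. These are the terms of $\widehat\fm\circ\widehat\fm$. The terms indexed by non-transverse faces vanish, because in that case $CF(\bL_i,\bL_j)=0$.
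\end{proof}

\subsection{The holomorphic limit}\label{sec:limit}

When the branes are in special position, a perturbation is needed to define the Fukaya products. Choose a small translation of each brane. For each sequence of branes this gives a vector $\delta\in U$, compatibly with the splittings $U=U'\oplus U''$. We call the choice \emph{regular} if every section $(v+\delta)^-$, for $v\in\alpha+M$, is transverse to zero on every stratum of $K^+$.

Almost every choice is regular. This follows from Sard's theorem, applied on each stratum to the map $\{(z,w):w\in U_z^+\}\to U$. The same argument shows that $\delta=0$ is regular for almost all positions of the branes.

For a regular choice and $\nu=k-2$, let $N(v)$ be the signed number of zeros of $(v+\delta)^-$ on $K$. By the proof of Lemma \ref{lem:hodge}, it counts the solutions in the class $v$ of the inhomogeneous Cauchy-Riemann equation $\dbar u=-\delta^-$. The series \eqref{eq:F} with these coefficients define the \emph{Fukaya structure} $m(T)$. For $\delta=0$ they are the unperturbed polygon counts.

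Fix $T$. Give $U^-$ the connection $\Pi\,\dd$ and the norm $|\cdot|_Y$ defined by $4\pi\ip{Y\cdot,\cdot}$. Over $[1,\infty)\times K^+$, consider the sections
\[
f_v(s,z)=s\,v^-+(s-1)\,\delta^-
\]
and the closed form
\begin{equation}\label{eq:path}
\Theta^\delta=\sum_{v\in\alpha+M}e\big(\tfrac12(Tv,v)+(\beta,v)\big)\Th(f_v).
\end{equation}
At $s=1$ it restricts to the part of $\Theta$ that contains no $\dd\overline T$.

\begin{lem}\label{lem:ineq}
If $\delta$ is small enough, then for all $s\ge1$ and $v\in\alpha+M$,
\[
\pi(Yv,v)+\tfrac12|f_v|_Y^2\ \ge\ C^{-1}\|v\|_z^2+\tfrac18|f_v|_Y^2-C .
\]
When $T=\tau$, the required smallness does not depend on $\tau$.
\end{lem}

\begin{proof}
We have $|v^-|_Y\le|f_v|_Y+|\delta^-|_Y$, and so $|v^-|_Y^2\le\frac65|f_v|_Y^2+6|\delta^-|_Y^2$. Also $\pi(Yv,v)=\pi\ip{Yv^+,v^+}-\frac14|v^-|_Y^2$. Hence the left side is at least
\[
\tfrac\pi4\ip{Yv,v}+\tfrac18|f_v|_Y^2-8\pi\ip{Y\delta,\delta}.
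\]
By Proposition \ref{prop:degen}(4) and Lemma \ref{lem:conv}, $\|\delta\|_z^2\le C|\delta|^2(1+\|v\|_z^2)$. So for small $\delta$ the last term can be absorbed. For scalar $Y$, the factor $Y$ is common to the two terms being compared.
\end{proof}

The next estimate allows us to take the limit $s\to\infty$ inside the lattice sum.

\begin{lem}\label{lem:uniform}
Let $\delta$ be as in Lemma \ref{lem:ineq}. If $\nu=k-2$, then
\[
\sum_{v\in\alpha+M}e^{-\pi(Yv,v)}\sup_{s\ge1}\int_{\{s\}\times K}|\Th(f_v)|<\infty .
\]
If $\nu=k-1$, then
\[
\sum_{v\in\alpha+M}e^{-\pi(Yv,v)}\int_{[1,\infty)\times K}|\Th(f_v)|<\infty .
\]
\end{lem}

\begin{proof}
Cut each chart into cubes $Q$ of a fixed small size in the coordinates \eqref{eq:coords}, and let $z_Q$ be the centre of $Q$. Project an orthonormal basis of $U_{z_Q}^-$ to $U_z^-$ and apply the Gram-Schmidt process. By Proposition \ref{prop:degen}(1), this gives a frame on $Q$ whose connection and curvature forms are bounded independently of $Q$. Also $\|v\|_z$ and $\|v\|_{z_Q}$ are uniformly comparable on $Q$.

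In this frame, $\Th(f)$ is a sum of boundedly many terms
\[
b(z)\,P(f)\,e^{-|f|_Y^2/2}\ \dd f_I\wedge\dd z_{I'},\qquad |I|+|I'|=\nu,
\]
with $b$ uniformly bounded and $P$ a monomial of degree at most $\nu$. By Lemma \ref{lem:ineq}, after multiplication by $e^{-\pi(Yv,v)}$ each term is bounded by
\[
C\exp\big(-\|v\|_{z_Q}^2/C\big)\,e^{-|f_I|^2/16}\,|\dd f_I\wedge\dd z_{I'}| .
\]

The domain of integration, $\{s\}\times Q$ or $[1,\infty)\times Q$, has dimension $\nu$. By Proposition \ref{prop:degen}(3), the maps $(f_I,z_{I'})$ from this domain to $\R^\nu$ belong to a single definable family. Its parameters are $v$, $\delta$, $s$, $Q$ and the chosen basis. The structure $\R_{\mathrm{an},\exp}$ is o-minimal \cite{DM}, so the number of isolated points in the fibres of this family is uniformly bounded. The area formula therefore bounds the integral of $e^{-|f_I|^2/16}|\dd f_I\wedge\dd z_{I'}|$ by a uniform constant.

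It remains to sum $\exp(-\|v\|_{z_Q}^2/C)$ over $v$ and $Q$. This sum converges by \eqref{eq:sum}.
\end{proof}

\begin{lem}\label{lem:local}
If $\nu=k-2$ and $\delta$ is small and regular, then $\int_{\{s\}\times K}\Th(f_v)\to N(v)$ as $s\to\infty$, for each $v\in\alpha+M$.
\end{lem}

\begin{proof}
Put $w=v+\delta$, so that $f_v=s\,w^--\delta^-$. For small $\delta$, we still have $\sn_e(w)\ne0$ on every non-transverse neck. Hence
\[
2\|w^-\|_z^2=\|w\|_z^2-(w,w)\ge\ell/C-(w,w),
\]
and the zero set of $w^-$ in $K^+$ is compact. By regularity it is finite and lies in $K$.

Outside a neighbourhood of the zeros, $|w^-|_Y\ge(1+\ell)^{1/2}/C$. By Proposition \ref{prop:degen}, both $|\delta^-|_Y$ and $s^{-1}|\nabla f_v|_Y$ are at most $C(1+\ell)^{1/2}$. So for large $s$ the integrand there is bounded by $C(s^2(1+\ell))^{\nu/2}\exp(-s^2(1+\ell)/C)$, and its integral tends to zero.

Near a zero $z_0$, substitute $z=z_0+z'/s$. The curvature terms tend to zero, and $f_v$ converges to an invertible affine function of $z'$. The Gaussian integral is the sign of $\det\nabla w^-(z_0)$. Under the identification of the determinant line with $\det(U^-)^\vee$, this is the sign of the polygon.
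\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mod}(2)]
Take $\delta=0$, which is regular for almost all positions. At fixed $s$, the form $\Th(f_v)$ is $\Phi_v$ with $Y$ replaced by $s^2Y$. Lemmas \ref{lem:uniform} and \ref{lem:local} and dominated convergence give
\begin{equation}\label{eq:limit}
F(T;\alpha,\beta)=\lim_{s\to\infty}\ \sum_{v\in\alpha+M}e\big(\tfrac12(Tv,v)+(\beta,v)\big)\int_K\Phi_v\big|_{Y\mapsto s^2Y}.
\end{equation}
At $s=1$ the sum is $\widehat F$. Since $Y=(T-\overline T)/2i$, this is the limit in which $\overline T$ is treated as an independent variable and sent to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cat}]
The transformation law was proved in Section \ref{sec:completion}, and \eqref{eq:anomaly} is Proposition \ref{prop:anomaly}. It remains to construct the isomorphism.

Integrating \eqref{eq:path} over $K$ gives operations $m^s+\dd s\,h^s$. Here $m^s$ comes from the sequences with $\nu=k-2$, and $h^s$ from those with $\nu=k-1$. The sections $f_v$ split as direct sums on the transverse faces. On compact intervals of $s$, Lemma \ref{lem:ineq} provides the decay used in the proof of Proposition \ref{prop:anomaly}. So that proof applies with $[1,\infty)$ in place of $\cH$. In terms of coderivations, it gives
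\[
(m^s)^2=0,\qquad \partial_sm^s=m^sh^s-h^sm^s .
\]
This is a pseudo-isotopy in the sense of \cite{Fuk10}.

Solve $\partial_s\fg^s=\fg^sh^s$ with $\fg^1=\mathrm{id}$. The coderivation $h^s$ strictly lowers word length. So $\fg^s$ is a finite sum of iterated integrals of $h$, and it is a coalgebra automorphism with linear term the identity. Moreover $\fg^sm^s(\fg^s)^{-1}$ is independent of $s$.

By Lemma \ref{lem:uniform}, $h^s$ is integrable on $[1,\infty)$, so $\fg^s$ has a limit $\fg^\infty$. By Lemmas \ref{lem:uniform} and \ref{lem:local}, $m^s$ tends to $m(T)$. At $s=1$, $m^s$ is the degree zero part of $\widehat\fm$. Hence $\fg^\infty$ is the required isomorphism.
\end{proof}

\begin{cor}\label{cor:pure}
If $L_i\cap L_j\ne0$ for all cyclically non-adjacent $i\ne j$, then $F=\widehat F$. In particular, $F$ itself obeys the modular law \eqref{eq:law}.
\end{cor}

\begin{proof}
There are no transverse faces, so the component of $\partial_sm^s$ for this sequence vanishes.
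\end{proof}

\section{Fukaya categories over global moduli}\label{sec:global}

\subsection{Modular curves}

Suppose that the branes are torsion. Then all the vectors $\alpha$ and $\beta$ are rational, and there are only finitely many sequences of branes and corners. By Proposition \ref{prop:theta}, there is a single torsion-free congruence subgroup $\Gamma$ for which every entry of $\widehat\fm$ is a form on $\Gamma\backslash\cH$ with values in the line bundle defined by $\rho_U$. We may also assume that $\rho_U=\rho_{U'}\rho_{U''}$ for every transverse face. So composition of operations respects these line bundles, and \eqref{eq:anomaly} is an equation on $\Gamma\backslash\cH$.

\begin{proof}[Proof of Theorem \ref{thm:hol}]
Here $\cH$ is the upper half plane. Write $\widehat\fm=\widehat m+\dd\bar\tau\,\widehat h$. Equation \eqref{eq:anomaly} gives
\[
\partial_{\bar\tau}\widehat m=\widehat m\,\widehat h-\widehat h\,\widehat m .
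\]
Call a section or form \emph{moderate} if it grows at most exponentially in the local height at each cusp. By Lemma \ref{lem:conv}, all entries of $\widehat m$ and $\widehat h$ are moderate.

We claim that every smooth moderate $(0,1)$-form with values in one of our line bundles is $\dbar$ of a smooth moderate section. Extend the bundle to the compactified curve, and twist it by a large multiple of the divisor of cusps. The form then becomes bounded, and $H^1$ of the bundle vanishes. By elliptic theory, the equation has a solution that is continuous on the compact curve and smooth away from the cusps. This proves the claim.

We now construct a coalgebra automorphism $\fg$ with $\fg_1=\mathrm{id}$ and $\partial_{\bar\tau}\fg=\fg\,\widehat h$. The equation for the component $\fg_k$ is
\[
\partial_{\bar\tau}\fg_k=\sum_{k'+k''=k+1}\fg_{k'}\circ\widehat h_{k''},\qquad k''\ge2 .
\]
Its right side involves only components $\fg_{k'}$ with $k'<k$. By induction, its product with $\dd\bar\tau$ is a moderate $(0,1)$-form with values in the bundle of $\rho_U$. The claim therefore provides a moderate modular solution $\fg_k$.

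Put $m'=\fg\,\widehat m\,\fg^{-1}$. Then $\partial_{\bar\tau}m'=0$, and the entries of $m'_k$ are moderate sections with automorphy factor $\rho_U$. So they are weakly holomorphic modular forms of weight $n(k-1)/2$. By Theorem \ref{thm:cat}, $m'(\tau)$ is isomorphic to $m(\tau)$.
\end{proof}

\subsection{Elliptic curves and orbifolds}

For $n=1$ the anomaly can be made explicit. Rigid polygons then have $U$ of signature $(1,k-2)$. If $U''$ is the space of a triangle and is negative definite, choose a coordinate $x$ on it with $(v,v)=-x(v)^2$, and put
\[
S(\bar\tau;\alpha'',\beta'')=\sum_{v\in\alpha''+M''}x(v)\,e\big(-\tfrac12\bar\tau\,x(v)^2+(\beta'',v)\big).
\]
This is the complex conjugate of a unary theta series of weight $3/2$.

\begin{cor}\label{cor:depth}
For $n=1$ and $y=\operatorname{Im}\tau$,
\[
\frac{\partial\widehat F}{\partial\bar\tau}=\frac{i}{\sqrt{8y}}\sum\pm\,\widehat F'\cdot S(\bar\tau;\alpha'',\beta'').
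\]
The sum runs over the ways of cutting off a triangle with negative definite $U''$ along a transverse diagonal, and over the choices of the new corner. The factor $\widehat F'$ is the completed count of the remaining rigid $k$-gons. In particular, the count of $(k+1)$-gons is mock modular of depth at most $k-2$.
\end{cor}

\begin{proof}
On a transverse face, exactly one of the two summands of $U$ is negative definite, and its space $D$ is a point. Its theta form thus has no component along its moduli space of discs. So its integral vanishes unless that polygon is a triangle. For a triangle, $\Phi_v=(2y)^{-1/2}e^{-2\pi yx^2}x\,\dd y$, with $\dd y=\frac i2\dd\bar\tau$. Now apply Proposition \ref{prop:anomaly}.
\end{proof}

The mock modularity in Corollary \ref{cor:depth} is of the kind found in \cite{BKZ1,BKZ2}. We make no assertion about finite depth when $n>1$.

The construction of $\widehat\fm$ involves no choices other than $J$. It is therefore equivariant under any finite group of affine automorphisms of $X$ that preserves $\omega$ and $J$, commutes with $A$, and permutes the oriented spin branes. Degrees are read modulo two if the group does not preserve the gradings. So the completions and their anomaly equation pass to the quotient orbifold.

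Corollaries \ref{cor:pure} and \ref{cor:depth} also account for the pattern seen for elliptic orbifolds. Triangles and parallelograms have no anomaly, and these are the shapes behind the modular coefficients for $\mathbb P^1_{3,3,3}$ and $\mathbb P^1_{2,4,4}$ in \cite{LZ}. Trapezoids, pentagons and hexagons have transverse diagonals, and they occur for $\mathbb P^1_{2,3,6}$. The particular values needed for the last two orbifolds lie at non-transversal positions, and are computed in \cite{LZ,BRZ,BKR}.

\subsection{An example of genus two}

Let $X=E\times E$ for an elliptic curve $E$, and take $A=M_2(\Q)$. Choose five pairwise transverse rational lines $l_0,\dots,l_4\subset\R^2$ whose polygon space $U_1$ has signature $(2,1)$. Take branes in generic position with directions $l_i\otimes\R^2$. Then $U=U_1\oplus U_1$ and $\nu=2=k-2$, so the holomorphic pentagons in $X$ are rigid.

The space $D$ is the hyperbolic plane of $U_1$. By Proposition \ref{prop:degen}(2), the period map sends each side of the pentagon $\overline K$ into a geodesic or to a point. Let $P$ be the closed geodesic polygon through the images of the five vertices.

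For generic $v=(v_1,v_2)$, the section $v^-$ has a zero on $D$ exactly when $v_1$ and $v_2$ span a positive plane. That zero is the orthogonal line $z_v$, and its index is the orientation $\operatorname{sgn}(v_1\wedge v_2)$ of the pair in the positive plane. Let $w_P$ denote the winding number of $P$. Up to an overall sign,
\[
F(T;\alpha,\beta)=\sum_{\substack{v\in\alpha+M\\ ((v_a,v_b))_{a,b}>0}}\operatorname{sgn}(v_1\wedge v_2)\,w_P(z_v)\ e\Big(\tfrac12\sum_{a,b}T_{ab}(v_a,v_b)+(\beta,v)\Big).
\]
By Theorem \ref{thm:mod}, this count of pentagons has a completion that transforms as a Siegel modular form of genus two and weight $3/2$.

\end{document}
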